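\documentclass[11pt]{article}

\usepackage{times}
\usepackage{amsmath,amsthm}
\usepackage{amsfonts}

\newtheorem*{lema}{Lemma}
\newtheorem*{thma}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\parskip=8pt

\title{Convex tiles of small surface area\\ from an irrational projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We use projection along a generic line, with an exponentially long window, to construct convex bodies that tile $\R^n$ by a prescribed lattice and have small surface area. For the lattice $\Z^n$ the area is $O(\sqrt{n\log n})$. This improves the bound $\sqrt{n}\,e^{O(\sqrt{\log n\log\log n})}$ of Naor and Regev and is within a factor $O(\sqrt{\log n})$ of the isoperimetric limit. The same construction determines the least surface area of a convex tile for every lattice, up to a factor $O((\log n)^{3/2})$, and shows that tiles of arbitrary shape can do better by at most this factor. Whether the logarithm can be removed for $\Z^n$ remains open.
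\end{abstract}

\subsection*{Introduction}

A basic question about periodic foams is how little surface a cell can have when its translates by $\Z^n$ fill space. The cube has area $2n$, while the isoperimetric inequality only demands area of order $\sqrt{n}$. Feige, Kindler and O'Donnell \cite{FKO} tied this gap to the theory of parallel repetition, and Kindler, O'Donnell, Rao and Wigderson \cite{KORW} closed it with cells of area $O(\sqrt{n})$ (see also \cite{AK}). Their cells are assembled from randomly shifted pieces and are not convex.

For \textit{convex} cells the best bound known to us is due to Naor and Regev \cite{NR}. By a recursion over rational subspaces defined by sparse matrices they obtain area $\sqrt{n}\,e^{O(\sqrt{\log n\log\log n})}$, and they ask whether $O(\sqrt{n})$ is possible. We reduce the excess factor to $O(\sqrt{\log n})$. This falls short of answering their question. What we do settle, up to a factor $O((\log n)^{3/2})$, is the order of the optimal area for every lattice, with or without convexity.

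Our construction resembles the ten dimensional sphere packing of Elser and Gravel \cite{EG}. They split the space of a lattice along an irrational subspace $X_\perp$, stop measuring length in $X_\perp$, and confine that component to a bounded window. Suitably rescaled, the short lattice vectors survive this operation, except for a few \textit{forbidden} vectors which the window excludes. We take $X_\perp$ to be a random line. The short vectors then retain a fixed fraction of their length, and the window can be made exponentially long before any forbidden vector appears. The window is in fact long enough that a thin tube around $X_\perp$ has more than the volume of a cell. Our tile is the Voronoi cell of a quadratic form whose ellipsoids are such tubes. Its volume lies almost entirely under facets belonging to very long lattice vectors, and these facets are far from the origin.

Two ingredients are borrowed. Averaging over lattices that have been compressed in one direction goes back to proofs of the Minkowski--Hlawka theorem, and second moments are a standard tool for lattice coverings \cite{Rogers}. For general lattices we use the canonical filtration and the reverse Minkowski theorem, in the manner of \cite{DR,RS}.

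A \textit{tile} for a lattice $\Lambda\subset\R^n$ is a measurable set whose $\Lambda$-translates partition $\R^n$ up to null sets. Its volume is $\det\Lambda$. We write $s(K)$ for the surface area (perimeter) of $K$ divided by its volume. The Euclidean length is $|x|$, and $\kappa_n$ is the volume of the unit ball. For a matrix, $\|A\|$ is the operator norm and $\|A\|_2$ the Hilbert--Schmidt norm. Throughout, $n\ge2$, logarithms are natural, and $C$ denotes absolute constants.

\subsection*{Lattices with few short vectors}

We begin by stretching $\Lambda$. Let $A$ be a positive definite symmetric matrix such that $L=A\Lambda$ satisfies
\begin{gather}
\sum_{z\in L\setminus\{0\}}e^{-|z|^2}\le \frac1n\,,\label{theta}\\
\text{every point of $\R^n$ is within distance $2^n$ of $L$.}\label{cover}
\end{gather}
For $\Lambda=\Z^n$ we will take $A$ to be a multiple of the identity, of size about $\sqrt{\log n}$. We construct a tile for $L$ and carry it back by $A^{-1}$. In this section and the next, $n$ is assumed to exceed a sufficiently large absolute constant.

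Let $N(r)$ count the points of $L$ with $|z|\le r$. By \eqref{theta}, $N(\sqrt n)\le 2e^n$. Taking differences, every ball of radius $\sqrt n/2$ contains at most $2e^n$ points of $L$. Averaging over the center of the ball gives
\begin{equation}\label{det}
\kappa_n(\sqrt n/2)^n\le 2e^n\det L\,.
\end{equation}
A ball of radius $r$ is covered by at most $(1+4r/\sqrt n)^n$ balls of radius $\sqrt n/2$, so
\begin{equation}\label{medium}
N(r)\le 2\,(5e\,r/\sqrt n)^n\qquad (r\ge\sqrt n).
\end{equation}
At very large radii the count is nearly sharp. Put $R=n^22^n$. By \eqref{cover}, the Voronoi cells of the points counted by $N(r)$ lie in the ball of radius $r+2^n$, and therefore
\begin{equation}\label{long}
N(r)\le\Big(1+\frac2n\Big)\frac{\kappa_nr^n}{\det L}\qquad(r\ge R).
\end{equation}
We call a non-zero $z\in L$ \textit{short}, \textit{medium} or \textit{long} according to Table 1.

\renewcommand\arraystretch{1.4}
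\begin{table}[t]
\begin{center}
\begin{tabular}{lcl}
class & length & behavior under a random projection\\
\hline
short & $0<|z|\le\sqrt n$ & keeps a tenth of its length\\
medium & $\sqrt n<|z|\le R$ & stays longer than $\sqrt n/100$\\
long & $|z|>R$ & on average no denser than $(1+2/n)/\det L$
\end{tabular}
\caption{The three classes of vectors in $L$. The last column is made precise in the proof of the lemma.}
\end{center}
\end{table}

\subsection*{An irrational line and its window}

A unit vector $u$ decomposes space into the line $X_\perp=\R u$ and its orthogonal complement $X_{||}$. We write $x=x_{||}+x_\perp$ accordingly.

\noindent\textbf{Construction D}. Put $\rho=\sqrt n/300$ and $\varepsilon=\kappa_n\rho^n/(n\det L)$. Define the quadratic form, ellipsoid and cell
\begin{gather*}
q(x)=|x_{||}|^2+\varepsilon^2|x_\perp|^2,\qquad E=\{x\colon q(x)\le\rho^2\},\\
D=\{x\colon q(x)\le q(x-z)\ \text{for all } z\in L\}.
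\end{gather*}
The tile for $\Lambda$ is $A^{-1}D$.

As the Voronoi cell of a positive definite form, $D$ is a convex polytope and a tile for $L$. The role of the window is played by the long axis of $E$, of half-length $\rho/\varepsilon$. The value of $\varepsilon$ was chosen so that
\[
\vol E=n\det L\,,
\]
and \eqref{det} gives $\varepsilon\le(2/n)(e/150)^n\le n^{-1/2}$.

Let $q(x,z)$ be the bilinear form of $q$. For $z\ne0$ we need the relative volumes of a lens and of a cap:
\[
\omega(z)=\frac{\vol\big(E\cap(E+z)\big)}{\vol E}\,,\qquad
\gamma(z)=\frac{\vol\{x\in E\colon q(x,z)\ge(1-\frac1n)\,q(z)/2\}}{\vol E}\,.
\]
Both are non-increasing functions of $q(z)$. The lens lies in a $q$-ball of squared radius $\rho^2-q(z)/4$, and the cap lies in one of squared radius $\rho^2-q(z)/5$. Since $n/\rho^2=90000$, both $\omega$ and $\gamma$ are bounded by
\[
g(z)=\begin{cases}e^{-9000\,q(z)}&\text{if } q(z)\le n/10^4,\\ 0&\text{otherwise.}\end{cases}
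\]
For fixed $x\in E$, the vectors $z$ whose cap contains $x$ form a $q$-ball of radius at most $\rho/(1-\frac1n)$. By Fubini's theorem,
\begin{equation}\label{integrals}
\int\omega(z)\,dz=n\det L\,,\qquad \int\gamma(z)\,dz\le 3n\det L\,.
\end{equation}

Two kinds of long vectors require attention. Put
\[
M=2\|A\|_2+4\sqrt{\log n}\,\|A\|\,.
\]
A long vector is \textit{forbidden} if $q(z)<\rho^2/4$, and \textit{skew} if $|Az_{||}|>M|z_{||}|/\sqrt n$. We call $z$ \textit{exceptional} if it is short, medium or skew.

\begin{lema}
The direction $u$ can be chosen so that
\begin{itemize}
\item[(a)] no vector is forbidden, and $q(z)\ge 1/9000$ for all non-zero $z\in L$;
\item[(b)] the sum of $\gamma(z)$ over the exceptional vectors is at most $n^{-2}$;
\item[(c)] $\vol(D\setminus E)\le (8/n)\det L$.
\end{itemize}
\end{lema}

\begin{proof}
Choose $u$ uniformly on the unit sphere.

\textit{Short and medium vectors.} Let $G$ be the sum of $g(z)$ over these two classes. For $z\ne0$ and $0<t\le1$,
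\begin{equation}\label{angle}
\Pr\big(|z_{||}|\le t|z|\big)\le t^{n-1}.
\end{equation}
Indeed, the event confines $u$ to two spherical caps of base radius $t$, and each has area at most that of a hemisphere of radius $t$.

If $|z_{||}|>|z|/10$, then $g(z)\le e^{-90|z|^2}$. By \eqref{theta} these bounds sum to at most $n^{-90}$. Using \eqref{angle} for the opposite case, the short vectors contribute at most $n^{-90}+2e^n10^{1-n}$ to $\Ex G$.

A medium vector has $g(z)=0$ unless $|z_{||}|\le\sqrt n/100$. By \eqref{medium} and \eqref{angle}, the shell $2^j\sqrt n<|z|\le2^{j+1}\sqrt n$ contributes at most
\[
2\,(10e\,2^j)^n\,(100\cdot2^j)^{1-n}=200\cdot 2^j\,(e/10)^n .
\]
Only shells with $j\ge0$ and $2^j\le R$ occur, and their total is at most $400\,n^2(e/5)^n$. Hence
\begin{equation}\label{G}
\Ex G\le n^{-80}.
\end{equation}

\textit{Long vectors.} For any non-increasing function $f\ge0$ we claim that
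\begin{equation}\label{mean}
\Ex\sum_{z\ \mathrm{long}}f(q(z))\le\Big(1+\frac2n\Big)\frac{1}{\det L}\int f(q(x))\,dx\,.
\end{equation}
The integral does not depend on $u$, so it equals the integral of $F(x)=\Ex f(q(x))$. The function $F$ is a non-increasing function of $|x|$, so each set $\{F>\lambda\}$ is a ball about the origin. This ball contains long vectors only if its radius is at least $R$, and then \eqref{long} applies. Integrating over $\lambda$ proves \eqref{mean}. In particular, the expected number of forbidden vectors is at most $2n\,2^{-n}$.

\textit{Skew vectors.} Fix a long vector $z$ and put $\hat z=z/|z|$. Condition on the angle $\varphi$ between $u$ and $z$, which fixes $q(z)$ and $\gamma(z)$. Then $u=\hat z\cos\varphi+w\sin\varphi$, with $w$ uniform on the unit sphere of $z^\perp$, and
\[
z_{||}=|z|\sin\varphi\,\big(\hat z\sin\varphi-w\cos\varphi\big).
\]
If $\gamma(z)>0$, then $\sin\varphi\le\sqrt n/(100R)\le n^{-1/2}$, and so
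\[
|Az_{||}|\le\big(\|A\|/\sqrt n+|Aw|\big)\,|z_{||}|\,.
\]
The function $w\mapsto|Aw|$ has Lipschitz constant at most $\|A\|$ and mean at most $\|A\|_2/\sqrt{n-1}$. By concentration on the sphere \cite{Ledoux}, it exceeds its mean by more than $t\|A\|$ with probability at most $e^{-(n-2)t^2/2}$. Taking $t=3\sqrt{(\log n)/n}$ shows that $z$ is skew with conditional probability at most $n^{-4}$. With \eqref{integrals} and \eqref{mean} we obtain
\begin{equation}\label{skew}
\Ex\sum_{z\ \mathrm{skew}}\gamma(z)\le n^{-4}\,\Ex\sum_{z\ \mathrm{long}}\gamma(z)\le6n^{-3}.
\end{equation}

\textit{The part of $D$ outside $E$.} Let $\nu(x)$ count the $z\in L$ with $x-z\in E$. For $x$ uniform in $D$, the mean of $\nu$ is $n$ and the mean of $\nu^2$ is $n\big(1+\sum_{z\ne0}\omega(z)\big)$. On $D\setminus E$ we have $\nu=0$, because the origin is a $q$-nearest lattice point there. Chebyshev's inequality gives
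\[
\frac{\vol(D\setminus E)}{\det L}\le\frac1n\Big(1+\sum_{z\ne0}\omega(z)-n\Big).
\]
By \eqref{integrals}, \eqref{G} and \eqref{mean}, the sum on the right has expectation at most $n^{-80}+n+2$. The left side therefore has expectation at most $4/n$.

\textit{Choice of $u$.} By Markov's inequality, (c) holds with probability at least $1/2$. By \eqref{G} and \eqref{skew}, the inequality
\[
G+\sum_{z\ \mathrm{skew}}\gamma(z)\le n^{-2}
\]
fails with probability at most $7/n$. A forbidden vector exists with probability at most $2n\,2^{-n}$. Some $u$ avoids all three failures, and for it (b) and (c) hold. A short or medium vector with $q(z)<1/9000$ would make $G>1/e$, and long vectors have $q(z)\ge\rho^2/4\ge1/9000$. This proves (a).
\end{proof}

\subsection*{Surface area of the cell}

A facet close to the origin has a large area relative to the pyramid beneath it. The lemma shows that the pyramids beneath such facets hold only a fraction $O(1/n)$ of the volume, which is small enough.

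\begin{thma}[Area bound]
If $A$ satisfies \eqref{theta} and \eqref{cover}, then $\Lambda$ has a convex tile $K$ with
\[
s(K)\le C\big(\|A\|_2+\sqrt{\log n}\,\|A\|\big).
\]
Condition \eqref{cover} is needed only when $n$ exceeds an absolute constant.
\end{thma}

\begin{proof}
First let $n$ be large, take $u$ from the lemma, and put $K=A^{-1}D$. Each facet of $D$ lies in a hyperplane $q(x,z)=q(z)/2$ with $z\in L$. Let $p_z$ be the fraction of the volume of $D$ in the pyramid joining this facet to the origin, so that $\sum p_z=1$. The fractions are the same for $K$, whose corresponding facet is at distance
\[
h_z=\frac{q(z)}{2\,|A(z_{||}+\varepsilon^2z_\perp)|}
\]
from the origin. The volume formula for pyramids gives
\begin{equation}\label{area}
s(K)=n\sum_z\frac{p_z}{h_z}\,.
\end{equation}

Suppose $z$ is not exceptional. It is then long and not skew, so
\[
|A(z_{||}+\varepsilon^2z_\perp)|\le\Big(\frac{M}{\sqrt n}+\varepsilon\|A\|\Big)\sqrt{q(z)}\le\frac{2M}{\sqrt n}\sqrt{q(z)}\,.
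\]
Since $z$ is not forbidden, $\sqrt{q(z)}\ge\rho/2$, and hence $1/h_z\le2400M/n$. These facets contribute at most $2400M$ to \eqref{area}.

For an exceptional $z$ we use only (a), which gives
\[
1/h_z\le2\|A\|/\sqrt{q(z)}\le190\,\|A\|\,.
\]
The points of its pyramid in $D$ with $q(x,z)\ge(1-\frac1n)q(z)/2$ make up a fraction $1-(1-\frac1n)^n\ge1/2$ of that pyramid. Each such point lies either in $D\setminus E$ or in the cap measured by $\gamma(z)$. The pyramids have disjoint interiors, so (b) and (c) give
\[
\sum_{z\ \mathrm{exceptional}}p_z\le2\Big(\frac8n+n\cdot n^{-2}\Big)=\frac{18}n\,.
\]
The exceptional facets thus contribute at most $3420\,\|A\|$ to \eqref{area}, which proves the bound for large $n$.

For bounded $n$, let $D$ be the ordinary Voronoi cell of $L$. By \eqref{theta}, non-zero vectors have $|z|^2\ge\log 2n>1$. Then $1/h_z\le2\|A\|$, and \eqref{area} gives $s(K)\le2n\|A\|\le C\|A\|$.
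\end{proof}

\subsection*{The cubic lattice and general lattices}

It remains to choose $A$. For $\Z^n$ a dilation is enough.

\begin{thma}[Cubic lattice]
For every $n\ge2$ there is a convex polytope of surface area at most $C\sqrt{n\log n}$ whose translates by $\Z^n$ tile $\R^n$.
\end{thma}

\begin{proof}
Take $A=aI$ with $a^2=2\log n+2$. The sum in \eqref{theta} is
\[
\Big(\sum_{k\in\Z}e^{-a^2k^2}\Big)^n-1\le\big(1+3e^{-a^2}\big)^n-1\le e^{3/(e^2n)}-1\le\frac1n\,.
\]
The covering radius of $a\Z^n$ is $a\sqrt n/2\le2^n$. The area bound applies with $\|A\|_2=a\sqrt n$ and $\|A\|=a$, and the tile has volume 1.
\end{proof}

For a general lattice the obstruction to small area comes from dense sublattices. Define
\[
h(\Lambda)=\max_{\Lambda'}\ \sqrt r\,(\det\Lambda')^{-1/r},
\]
where $\Lambda'$ runs over the non-zero sublattices of $\Lambda$ and $r$ is the rank of $\Lambda'$. For example, $h(\Z^n)=\sqrt n$. A lattice is \textit{stable} if it has determinant 1 and all its sublattices have determinant at least 1. We need three published facts.

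\begin{itemize}
\item \textit{Canonical filtration} \cite{Grayson,RS}. There are primitive sublattices $0=\Lambda_0\subset\dots\subset\Lambda_k=\Lambda$ and numbers $a_1>\dots>a_k>0$ with the following property. Let $W_j$ be the orthogonal complement of $\Lambda_{j-1}$ in the span of $\Lambda_j$, and let $\Gamma_j$ be the projection of $\Lambda_j$ into $W_j$. Then $a_j\Gamma_j$ is stable.
\item \textit{Reverse Minkowski theorem} \cite{RS}. A stable lattice in $\R^n$ satisfies $\sum_y e^{-\pi t^2|y|^2}\le3/2$, where $t=10(\log n+2)$ and the sum is over all lattice vectors.
\item \textit{Transference} \cite{Ban}. The covering radius of a lattice in $\R^n$, multiplied by the length of a shortest non-zero dual vector, is at most $n/2$.
\end{itemize}

\begin{thma}[General lattices]
Let $\Lambda\subset\R^n$ be any lattice, $n\ge2$. Every tile $K$ for $\Lambda$, convex or not, has $s(K)\ge2h(\Lambda)$. There is a convex tile with
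\[
s(K)\le C(\log n)^{3/2}\,h(\Lambda)\,.
\]
\end{thma}

\begin{proof}
For the lower bound we may assume that $K$ has finite perimeter. Slice it parallel to the span of a sublattice $\Lambda'$ of rank $r$. Almost every slice has $r$-dimensional volume $v\le\det\Lambda'$, because its $\Lambda'$-translates overlap only in null sets. By the isoperimetric inequality its perimeter is at least
\[
r\kappa_r^{1/r}v^{1-1/r}\ge2\sqrt r\,(\det\Lambda')^{-1/r}\,v\,.
\]
The perimeter of $K$ is at least the integral of the perimeters of its slices, so $s(K)\ge2h(\Lambda)$.

For the upper bound, let $A_0$ act on $W_j$ as multiplication by $a_j$. The lattice $A_0\Lambda$ has determinant 1, and we check that it is stable. Filter a sublattice by its intersections with the $A_0\Lambda_j$. The $j$th quotient projects injectively onto a sublattice of $a_j\Gamma_j$, and orthogonal projection does not increase determinants. Each quotient therefore has determinant at least 1, and so does the sublattice.

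Put $A=\sqrt{2\pi}\,t\,A_0$, with $t$ as above. Non-zero vectors of $A_0\Lambda$ have length at least 1, so the reverse Minkowski theorem gives
\[
\sum_{z\in A\Lambda\setminus\{0\}}e^{-|z|^2}
=\sum_{y\in A_0\Lambda\setminus\{0\}}e^{-2\pi t^2|y|^2}\le\tfrac12e^{-\pi t^2}\le\frac1n\,.
\]
A primitive dual vector $w$ of $A_0\Lambda$ has length $\det(A_0\Lambda\cap w^\perp)\ge1$. By transference, $A\Lambda$ has covering radius at most $\sqrt{2\pi}\,tn/2$, which is below $2^n$ for large $n$. Thus the area bound applies.

Finally, let $r_j$ be the rank of $\Lambda_j$. Since $a_1>\dots>a_j$, we have $\det\Lambda_j\le a_j^{-r_j}$, and therefore $a_j\sqrt{r_j}\le h(\Lambda)$. The $i$th largest eigenvalue of $A_0$ is some $a_j$ with $r_j\ge i$, so it is at most $h(\Lambda)/\sqrt i$. Hence
\[
\|A_0\|\le h(\Lambda)\,,\qquad \|A_0\|_2\le\sqrt{1+\log n}\;h(\Lambda)\,.
\]
The area bound now gives $s(K)\le Ct\sqrt{\log n}\,h(\Lambda)$, as required.
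\end{proof}

We close with the question of Naor and Regev. In our tile for $\Z^n$, the facets belonging to short and medium vectors, including any that belong to the unit vectors $e_i$, have total area only $O(\sqrt{\log n})$. The unit vectors are nevertheless responsible for the remaining logarithm. Condition \eqref{theta} forces $|Ae_i|^2\ge\log n$ for every $i$, hence $\|A\|_2^2\ge n\log n$, so no other choice of $A$ makes the area bound any smaller in order. We do not know whether a convex tile of a different kind can reach area $O(\sqrt n)$.

\end{document}
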